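\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\A{{\mathbb A}}
\def\Gm{{\mathbb G}_{m}}
\def\QQ{\overline{\mathbb Q}}
\def\cO{{\mathcal O}}
\def\cE{{\mathcal E}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cL{{\mathcal L}}
\def\cI{{\mathcal I}}

\title[Arithmetic degrees along rational maps]
{Arithmetic degrees along rational maps and greatest common divisors on semi-abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a self-morphism of a semi-abelian variety over $\QQ$ and $x$ a point with Zariski dense orbit.
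We prove that, for every rational map $\varphi$, the height of $\varphi(f^{n}(x))$ and the degree of $\varphi\circ f^{n}$ have the same exponential growth rate, and we give an asymptotic formula for this height.
For an embedding $\varphi$, the equality of rates is the theorem of Matsuzawa and Sano.
The asymptotic formula comes from an unconditional proof, for all semi-abelian varieties, of the bound on greatest common divisors predicted by Vojta's conjecture.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a semi-abelian variety and $f\colon X\longrightarrow X$ a morphism, both defined over $\QQ$.
Then $f=T_{a}\circ g$ for a translation $T_{a}$ and a group endomorphism $g$.
Let $h$ be the Weil height given by a projective embedding of $X$, and put $h^{+}=1+h$.
The {\it arithmetic degree} of $x\in X(\QQ)$ is
\[
\alpha_{f}(x)=\lim_{n\to\infty}h^{+}(f^{n}(x))^{1/n}.
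\]
The Kawaguchi--Silverman conjecture \cite{ks} predicts that it equals the first dynamical degree $\delta_{f}$ when the orbit of $x$ is Zariski dense.
After the cases of tori \cite{sil14} and abelian varieties \cite{ks2,sil17}, Matsuzawa and Sano \cite[Theorem 1.1]{ms} proved this for all semi-abelian varieties.
They also showed that $\alpha_{f}(x)$ always exists, and computed the set $A(f)$ of its values.
See \cite{survey} for a survey.

These results measure the point $f^{n}(x)$ as a whole.
They do not tell us how large a given coordinate, or a given rational function, is at that point.
The difficulty is that the values of the numerator and the denominator might have a large common factor.
For a rational map $\varphi\colon X\dashrightarrow\P^{N}$, put
\[
\alpha_{f}(x;\varphi)=\lim_{n\to\infty}h^{+}(\varphi(f^{n}(x)))^{1/n},\qquad
\delta_{f}(\varphi)=\lim_{n\to\infty}\deg(\varphi\circ f^{n})^{1/n},
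\]
whenever the limits exist.
If $\varphi$ is an embedding, these are $\alpha_{f}(x)$ and $\delta_{f}$.
Heights of individual functions along orbits were considered by Dimitrov \cite{dim} and by Bell, Hu and Satriano \cite{bhs}.

In this paper we extend the theorem of Matsuzawa and Sano to every $\varphi$.
Let $B_{\varphi}$ be the identity component of the group $\{c\in X\mid\varphi\circ T_{c}=\varphi\}$.

\begin{thm}\label{main}
Let $X$ be a semi-abelian variety, $f=T_{a}\circ g$ a self-morphism of $X$ and $\varphi\colon X\dashrightarrow\P^{N}$ a rational map, all defined over $\QQ$.
\begin{enumerate}
\item[\rm (1)] Suppose $f$ is surjective. Let $B_{\infty}$ be the largest $g$-stable semi-abelian subvariety of $B_{\varphi}$, and $\bar f$ the self-morphism of $X/B_{\infty}$ induced by $f$. Then $\delta_{f}(\varphi)$ exists and equals $\delta_{\bar f}$.
\item[\rm (2)] Suppose the orbit of $x\in X(\QQ)$ is Zariski dense. Then $\varphi$ is defined at $f^{n}(x)$ for all large $n$, the limit $\alpha_{f}(x;\varphi)$ exists, and
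\[
\alpha_{f}(x;\varphi)=\delta_{f}(\varphi).
\]
\item[\rm (3)] For arbitrary $f$ and $x$, there is $r\geq1$ such that one of the following holds on each residue class modulo $r$. Either $\varphi$ is undefined at $f^{n}(x)$ for all large $n$ in the class, or $h^{+}(\varphi(f^{n}(x)))^{1/n}$ is defined for all large $n$ in the class and converges along it to an element of $A(f)$.
\end{enumerate}
\end{thm}

\begin{rmk}
If $X$ has no $g$-stable semi-abelian subvariety other than $0$ and $X$, then $\alpha_{f}(x;\varphi)=\delta_{f}$ for every dense orbit and every non-constant rational function $\varphi$.
Residue classes are needed in (3): take $f(u,v)=(v^{2},u^{2})$ on $\Gm^{2}$, $x=(2,1)$ and $\varphi=u$.
\end{rmk}

Much more than the exponential rate can be determined, because the common factor turns out to be negligible.
Let $T$ be the maximal torus of $X$.
By an {\it equivariant compactification} we mean $\overline{X}=X\times^{T}\overline{T}$, where $\overline{T}$ is a smooth projective toric variety.
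It has finitely many $X$-orbits, which we call {\it strata}.
For a closed subscheme $Z\subset\overline{X}$, let $h_{Z}$ be the associated height, or generalized logarithmic greatest common divisor \cite{sil87,sil05}.

Let $q_{\varphi}\colon X\longrightarrow X/B_{\varphi}$ be the quotient map.
The map $\varphi$ descends to $X/B_{\varphi}$, and on a suitable equivariant compactification of $X/B_{\varphi}$ its indeterminacy locus contains no stratum (Lemma \ref{good compactification}).
Let $D_{\varphi}$ be the pull-back of the hyperplane class to such a compactification.

\begin{thm}\label{main2}
Let $X$, $f$ and $\varphi$ be as in Theorem \ref{main}, and suppose the orbit of $x\in X(\QQ)$ is Zariski dense.
\begin{enumerate}
\item[\rm (1)] Let $Z$ be a closed subscheme of codimension at least two in an equivariant compactification of $X$, containing no stratum. Then
\[
\lim_{n\to\infty}\frac{h_{Z}(f^{n}(x))}{h^{+}(f^{n}(x))}=0.
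\]
\item[\rm (2)] If $\varphi$ is not constant, then
\[
\lim_{n\to\infty}\frac{h(\varphi(f^{n}(x)))}{h_{D_{\varphi}}(q_{\varphi}(f^{n}(x)))}=1.
\]
\end{enumerate}
\end{thm}

\begin{rmk}
The condition on strata is automatic for abelian varieties.
It cannot be dropped in general, as the orbit $(6^{n},10^{n})$ and the point $Z=\{(0,0)\}$ of $\P^{1}\times\P^{1}$ show.
Limits of the type (1) were studied by Matsuzawa \cite{mat} assuming Vojta's conjecture.
\end{rmk}

We deduce Theorem \ref{main2} from the following statement, which involves no dynamics and occupies most of the paper.

\begin{thm}\label{main gcd}
Let $X$ be a semi-abelian variety over $\QQ$ and $\Gamma\subset X(\QQ)$ a finitely generated subgroup.
Let $Z$ be a closed subscheme of codimension at least two in an equivariant compactification $\overline{X}$, containing no stratum.
Then for every $\epsilon>0$ there is a proper Zariski closed subset of $X$ outside which every $x\in\Gamma$ satisfies
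\[
h_{Z}(x)\leq\epsilon\,h^{+}(x).
\]
\end{thm}

\begin{cor}\label{vojta}
Vojta's main conjecture holds for every smooth projective variety $Y$ over a number field $K$ that is birational over $\QQ$ to an abelian variety.
That is, for an effective divisor $D$, a finite set of places $S$ and $\epsilon>0$, we have $m_{S}(D,y)+h_{K_{Y}}(y)\leq\epsilon h^{+}(y)+O(1)$ for all $y\in Y(K)$ outside a proper closed subset.
\end{cor}

\begin{rmk}
For tori, bounds as in Theorem \ref{main gcd} were obtained from the subspace theorem by Bugeaud, Corvaja and Zannier \cite{bcz}, Corvaja and Zannier \cite{cz}, and Levin \cite{lev}.
Silverman \cite{sil05} showed that Vojta's conjecture implies such bounds for products involving elliptic curves.
McKinnon \cite{mck} treated squares of elliptic curves of rank one, and the analogue for entire curves is in \cite{nwy}.
To our knowledge, the following special case of Theorem \ref{main2} was open.
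Let $E_{1},E_{2}$ be elliptic curves over $\Q$, let $(P_{1},P_{2})$ be a rational point generating a Zariski dense subgroup of $E_{1}\times E_{2}$, and let $d_{i,n}$ be the denominator of the abscissa of $nP_{i}$. Then $\log\gcd(d_{1,n},d_{2,n})=o(n^{2})$.

Our proof is ineffective, and it gives no rate of convergence in Theorem \ref{main2}.
\end{rmk}

The proof of Theorem \ref{main gcd} uses the method of Vojta \cite{vo91} and Faltings \cite{fal}.
We write the auxiliary sections as Bombieri does \cite{bom}, and use the weights of \cite{vo96,rem} for the toric part.
The new point is a dimension count on a product of $m$ factors.
Vanishing to high order along $Z$ in one factor costs a proportion $O(1/m^{2})$ of the sections, because $Z$ has codimension two.
It can therefore be imposed in many factors separately, so the places at which the $m$ points approach $Z$ need not be related to each other.

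The paper is organized as follows.
In \S\ref{sec:prelim} we fix notation and state the results that we quote.
In \S\ref{sec:moving} we derive a Mordell--Lang statement with moving targets from a theorem of R\'emond.
In \S\ref{sec:gcd} we prove Theorem \ref{main gcd} and Corollary \ref{vojta}.
In \S\ref{sec:dyn} we prove Theorems \ref{main} and \ref{main2}.

\section{Notation and Preliminaries}\label{sec:prelim}

\subsection{Notation}

The ground field is $\QQ$, and varieties are irreducible.
\begin{itemize}
\item On projective space, $h$ is the absolute logarithmic height defined by maximum norms. It is additive under Segre and Veronese embeddings. The height of a polynomial or a linear form is the projective height of its coefficients.
\item $\sum_{v}$ is the normalized sum over the places of a number field containing the data. We write $O_{v}(1)$ for a quantity that is bounded at each place and vanishes outside a fixed finite set of places.
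\item $F\ll G$ means $F=O(G)$, and $F\asymp G$ means $F\ll G\ll F$.
\item A sequence of points of a variety is {\it generic} if every proper closed subset contains only finitely many of its terms.
\item For divisor classes, $D\leq D'$ means that $D'-D$ is pseudo-effective. Intersection numbers of nef classes are monotone for this order.
\end{itemize}

\subsection{Heights and degrees}

If $\rho$ is a morphism of quasi-projective varieties, then $h^{+}\circ\rho\ll h^{+}$. If $\rho$ is finite, then $h^{+}\circ\rho\asymp h^{+}$.

Let $X$ be a semi-abelian variety and $H$ an ample divisor on an equivariant compactification.
For a rational map $\psi$ from $X$ to a projective space, put
\[
\deg\psi=1+(\psi^{*}\cO(1)\cdot H^{\dim X-1}).
\]
Maps to semi-abelian varieties are composed with a fixed projective embedding, so that $\delta_{f}=\lim(\deg f^{n})^{1/n}$.
On a point all degrees are $1$.

\begin{rmk}\label{degrees}
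We use three standard properties, with constants independent of $\psi$.
\begin{enumerate}
\item We have $\deg(\psi\circ T_{c})=\deg\psi$, since translations act trivially on numerical classes.
\item For a fixed surjective morphism $\rho$ of semi-abelian varieties, $\deg(\psi\circ\rho)\asymp\deg\psi$. Indeed, the degree of a hypersurface is comparable to that of its inverse image.
\item If the coordinate ratios of $\varphi_{0}$ are algebraic over the field generated by those of $\varphi_{1},\dots,\varphi_{r}$, then $\deg(\varphi_{0}\circ\psi)\ll\sum_{j\geq1}\deg(\varphi_{j}\circ\psi)$ for dominant $\psi\colon X\dashrightarrow X$. This is functoriality of heights over the function field $\QQ(X)$.
\end{enumerate}
\end{rmk}

\subsection{Canonical heights}\label{subsec:canonical}

Write $0\to T\to X\overset{\pi}{\to}A\to0$, and let $\chi_{1},\dots,\chi_{t}$ be a basis of the characters of $T$.
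Fix a symmetric very ample line bundle $L$ on $A$.
We have the weight decomposition
\[
H^{0}(X,\pi^{*}L)=\bigoplus_{\chi}H^{0}(A,L\otimes Q_{\chi}),\qquad Q_{\chi}\in\operatorname{Pic}^{0}(A).
\]
Let $\cE_{\chi}$ be a basis of the summand of weight $\chi$.
Its elements have no common zero on $X$, because $L\otimes Q_{\chi}$ is a translate of $L$.
The canonical metrics on the $Q_{\chi}$ give homomorphisms $\lambda_{\chi,v}$ from the $v$-adic points of $X$ to $\R$. They are additive in $\chi$ and satisfy
\begin{equation}\label{neron}
\log\frac{\max_{e\in\cE_{\chi}}|e(p)|_{v}}{\max_{e\in\cE_{0}}|e(p)|_{v}}=\lambda_{\chi,v}(p)+O_{v}(1)
\end{equation}
for each $\chi$ (see \cite[\S9.5]{bg}, \cite[\S2]{vo96}). Put
\[
|p|=\sum_{l=1}^{t}\sum_{v}|\lambda_{\chi_{l},v}(p)|,\qquad
\|p\|=\hat h_{L}(\pi(p))^{1/2},\qquad
\hat h(p)=|p|+\|p\|^{2}.
\]
Then $1+\hat h\asymp h^{+}$.
If $\Gamma\subset X(\QQ)$ is finitely generated, $|\cdot|$ and $\|\cdot\|$ extend to seminorms on $\Gamma\otimes\R$.
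By Northcott's theorem their sum is a norm on $\Gamma\otimes\R$, and $\|\cdot\|$ is a norm on $\pi(\Gamma)\otimes\R$.

\subsection{Results from Diophantine approximation}

\begin{thm}[R\'emond \cite{rem}]\label{remond}
Let $G$ be a semi-abelian variety, $\Gamma\subset G(\QQ)$ a finitely generated subgroup, and $V\subset G$ a closed subvariety of positive dimension with finite stabilizer.
There is $\epsilon>0$ such that the points of $V$ of the form $\gamma+z$, with $\gamma\in\Gamma$ and $\hat h(z)\leq\epsilon(1+\hat h(\gamma))$, are not Zariski dense in $V$.
\end{thm}

Recall that for such a $V$, the union of the positive-dimensional cosets contained in $V$ is a proper closed subset \cite{abr}.
For tori the theorem is due to Evertse \cite{ev02}.

Let $F\neq0$ be a power series in $m$ blocks of variables.
Its {\it index} with respect to $(D_{1},\dots,D_{m})$ is the minimum of $\sum_{i}|\tau_{i}|/D_{i}$ over the exponents $\tau=(\tau_{1},\dots,\tau_{m})$ occurring in $F$.

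\begin{thm}[Product theorem {\cite[\S3]{fal}, \cite{ev95}}]\label{product}
Given $m\geq2$, $b\geq1$ and $\sigma>0$, there is $C$ with the following property.
Let $D_{1},\dots,D_{m}$ be positive integers with $D_{i}\geq CD_{i+1}$.
Let $Q\neq0$ be a polynomial in $m$ blocks of $b$ variables, of degree at most $D_{i}$ in the $i$-th block, whose index at $(a_{1},\dots,a_{m})\in(\QQ^{b})^{m}$ is at least $\sigma$.
Then for some $i$ there is a polynomial $G\neq0$ in $b$ variables with
\[
G(a_{i})=0,\qquad\deg G\leq C,\qquad D_{i}\,h(G)\leq C(D_{1}+h(Q)).
\]
\end{thm}

The references give a proper subvariety of $\P^{b}$ through $a_{i}$ with such bounds on its degree and height. One obtains $G$ by specializing its Chow form.

\begin{lem}[Siegel's lemma {\cite[\S2.9]{bg}}]\label{siegel}
Let $\Sigma\subset\QQ^{N}$ be a non-zero subspace that is defined over a number field $K$ and is cut out by linear forms over $\QQ$ of height at most $\lambda$.
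Then $\Sigma$ contains a non-zero vector of height at most $(N/\dim\Sigma)(\lambda+\log N)+O_{K}(1)$.
\end{lem}

This is the Bombieri--Vaaler theorem, with the height of $\Sigma$ bounded by Hadamard's inequality.

\begin{thm}\label{known}\ 
\begin{enumerate}
\item[\rm (1)] {\rm(Faltings, Vojta \cite{vo96})} A closed subvariety of a semi-abelian variety that meets a finitely generated subgroup in a dense subset is a coset.
\item[\rm (2)] {\rm(\cite{bgt})} For an \'etale self-morphism of a quasi-projective variety, the times at which an orbit lies in a given closed subset form a finite union of arithmetic progressions and singletons.
\item[\rm (3)] {\rm(Evertse, van der Poorten--Schlickewei; see \cite[Chapter 2]{epsw})} Let $a(n)$ be a linear recurrence sequence of integers with non-zero characteristic roots, such that no quotient of two distinct roots is a root of unity. Then $|a(n)|^{1/n}$ converges.
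\end{enumerate}
\end{thm}

\section{Moving target lemma}\label{sec:moving}

Dimitrov \cite{dim} proposed a version of Faltings' theorem with moving targets.
We obtain a statement of this kind by placing the parameter space inside a torus.

\begin{lem}\label{moving}
Let $X$ be a semi-abelian variety, $\Gamma\subset X(\QQ)$ a finitely generated subgroup and $V\subset X\times\A^{N}$ a closed subvariety.
Let $B$ be the identity component of the stabilizer of $V$ in $X$.
If $(x_{n},u_{n})$ is a generic sequence in $V$ with $x_{n}\in\Gamma$, then
\[
h^{+}(x_{n}\bmod B)\ll h^{+}(u_{n}).
\]
\end{lem}

\begin{proof}
After a translation of $\A^{N}$, no coordinate is identically $0$ or $1$ on $V$.
Apply the map $u\mapsto(u,1-u)$ to each coordinate.
This gives a closed embedding $\iota$ of $(\A^{1}\setminus\{0,1\})^{N}$ in $\Gm^{2N}$, whose image contains no coset of positive dimension.
Thus a dense open subset $V'$ of $V$ is a closed subvariety of $X\times\Gm^{2N}$, and the identity component of its stabilizer is $B\times\{1\}$.

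The subvariety $V'/B$ of $(X/B)\times\Gm^{2N}$ has finite stabilizer.
If it is a point, there is nothing to prove.
Otherwise apply Theorem \ref{remond} to the image of $\Gamma\times\{1\}$.
Since the sequence is generic, we get $\hat h(\iota(u_{n}))>\epsilon(1+\hat h(x_{n}\bmod B))$ for all large $n$.
\end{proof}

\begin{cor}\label{comparable}
Let $x_{n}\in\Gamma$ be a generic sequence in $X$ and $\varphi\colon X\dashrightarrow\P^{N}$ a rational map.
Then $h^{+}(\varphi(x_{n}))\asymp h^{+}(q_{\varphi}(x_{n}))$ for large $n$.
\end{cor}

\begin{proof}
The upper bound holds because $\varphi$ factors through $q_{\varphi}$.
For the lower bound, apply Lemma \ref{moving} to the closure of the graph of $\varphi$ in an affine chart of $\P^{N}$.
\end{proof}

\section{Heights of subschemes of codimension two}\label{sec:gcd}

In this section we assume that Theorem \ref{main gcd} fails for $X$, $\Gamma$ and $Z$, and derive a contradiction.
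In particular $\dim X\geq2$.
We keep the notation of \S\ref{subsec:canonical}.

\subsection{Reductions}

Choose a very ample divisor $H$ on $\overline{X}$ such that $H-\pi^{*}L$ is ample and $\cI_{Z}(H)$ is globally generated.
Let $y_{0},y_{1}$ be general sections of $\cI_{Z}(H)$.
Then $y_{0}$ vanishes identically on no stratum, and $\{y_{0}=y_{1}=0\}$ has codimension two and contains $Z$.
We replace $Z$ by this larger subscheme.
Complete $y_{0},y_{1}$ to a basis $y=(y_{0},\dots,y_{N})$ of $H^{0}(\overline{X},H)$, use it to define $h$, and put $\psi=(y_{0}:y_{1})$.
Then $h_{Z}=h-h\circ\psi+O(1)$ outside $Z$.

There are only countably many closed subsets of $X$.
So there are $\epsilon>0$ and a generic sequence $x_{n}\in\Gamma$ such that $h_{n}:=h(x_{n})\to\infty$ and
\begin{equation}\label{assumption}
h(\psi(x_{n}))\leq(1-\epsilon)h_{n}.
\end{equation}

Consider the semi-abelian subvarieties $B\subset X$ such that $h^{+}(x_{n}\bmod B)=o(h_{n})$ along some subsequence; $X$ is one of them.
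Choose one of minimal dimension $b$, and pass to that subsequence.
Clearly $b\geq1$.
Write $q\colon X\longrightarrow X/B$ and $C_{n}=x_{n}+B$.
Since $\hat h(x_{n})\ll h_{n}$, we may pass to a further subsequence and assume that, in $\Gamma\otimes\R$,
\begin{equation}\label{cauchy}
\text{$x_{n}/h_{n}$ is Cauchy for $|\cdot|$, and $x_{n}/\sqrt{h_{n}}$ is Cauchy for $\|\cdot\|$.}
\end{equation}
After discarding finitely many terms, we also have:
\begin{itemize}
\item[$(*)$] $Z\cap C_{n}$ has codimension at least two in $C_{n}$, and $y_{0}$ vanishes identically on no $B$-orbit in the closure $\overline{C}_{n}\subset\overline{X}$.
\end{itemize}
The first condition holds for a general fiber of $q$.
For the second, the closure $\overline{B}\subset\overline{X}$ is the image of an equivariant compactification of $B$, so it has finitely many $B$-orbits.
Choose a point $o$ in each.
The conditions $y_{0}(x+o)\neq0$ define a dense open set of $x\in X$, because $y_{0}$ vanishes identically on no stratum.

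Fix a transcendence basis $z=(z_{1},\dots,z_{b})$ of $\QQ(X)$ over $\QQ(X/B)$.
For large $n$, it is regular at $x_{n}$ and gives \'etale coordinates on $C_{n}$ there.

\begin{lem}\label{no small}
For every $D$ there is $c>0$ such that, for all large $n$, every polynomial $G\neq0$ of degree at most $D$ with $G(z(x_{n}))=0$ satisfies $h(G)\geq ch_{n}$.
\end{lem}

\begin{proof}
Otherwise, along a subsequence, there are such polynomials $G_{n}$ with $h(G_{n})=o(h_{n})$.
Scale $G_{n}$ so that one coefficient is $1$, and let $u_{n}$ be its coefficient vector.
Passing to a further subsequence, we may assume that $(x_{n},u_{n})$ is generic in a closed subvariety $V$.
By Lemma \ref{moving}, $V$ is stable under a semi-abelian subvariety $B'$ with $h^{+}(x_{n}\bmod B')=o(h_{n})$.

The map $X/(B\cap B')^{0}\longrightarrow X/B\times X/B'$ is finite, so the minimality of $B$ gives $B\subset B'$.
Hence $C_{n}\times\{u_{n}\}\subset V$, and $G_{n}(z)$ vanishes identically on $C_{n}$.
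This forces $G_{n}=0$, a contradiction.
\end{proof}

We now fix the integers
\begin{equation}\label{parameters}
\kappa=\lceil(8t+6)/\epsilon\rceil,\qquad m=4(b+1)^{2}(\kappa+1)^{b},\qquad d=mb.
\end{equation}

\subsection{Divisors on a product of cosets}

Take $m$ terms far out in the sequence and rename them $x_{1},\dots,x_{m}$.
Take positive integers $s_{1}\geq\dots\geq s_{m}$.
Both choices will be specified in \S\ref{subsec:end}, and no implied constant depends on them.
Put
\[
w_{i}=s_{i}^{2},\qquad w=\prod_{i}w_{i}^{b},\qquad C=C_{1}\times\dots\times C_{m}.
\]
For $i<m$, $1\leq l\leq t$ and an integer $R\geq1$, let $\theta_{il}^{R}$ be the morphism from $X^{m}$ to a projective space whose coordinates at $p=(p_{1},\dots,p_{m})$ are
\[
e(p_{i})^{w_{i}}e'(p_{i+1})^{w_{i+1}},\qquad
(e,e')\in(\cE_{R\chi_{l}}\times\cE_{-R\chi_{l}})\cup(\cE_{-R\chi_{l}}\times\cE_{R\chi_{l}}).
\]

Let $T_{B}$ be the maximal torus of $B$.
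Then $C$ is a $T_{B}^{m}$-torsor over $A_{C}=C/T_{B}^{m}$.
Let $\chi_{il}$ be the character $p\mapsto\chi_{l}(w_{i}p_{i}-w_{i+1}p_{i+1})$ of $T_{B}^{m}$.
Choose a smooth projective fan for $T_{B}^{m}$ such that each $\chi_{il}$ has constant sign on each cone, and each projection to $T$ maps cones into cones of the fan of $\overline{T}$.
Let $W\longrightarrow A_{C}$ be the associated bundle of toric varieties.
It is a $B^{m}$-equivariant compactification of $C$, of dimension $d$, and the projections extend to equivariant morphisms $\rho_{i}\colon W\longrightarrow\overline{C}_{i}$.

We define divisor classes on $W$.
Let $H_{i}$ and $L_{i}$ be the pull-backs of $H$ and $\pi^{*}L$ by $\rho_{i}$, and put $N_{i}=w_{i}L_{i}+w_{i+1}L_{i+1}$.
Let $\mu_{i}^{\pm}$ be the pull-back of $L$ by $p\mapsto\pi(s_{i}p_{i}\pm s_{i+1}p_{i+1})$.
By the theorem of the cube,
\begin{equation}\label{cube}
\mu_{i}^{+}+\mu_{i}^{-}\sim2N_{i}.
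\end{equation}
Let $\nu_{il}$ be the boundary divisor which on each fiber of $W\longrightarrow A_{C}$ is the sum of the zero divisor and the polar divisor of $\chi_{il}$.

Locally over $A_{C}$, the coordinates of $\theta_{il}^{R}$ are $\chi_{il}^{\pm R}$ times functions on the base, and for each sign these functions have no common zero.
So $\theta_{il}^{R}$ extends to $W$, and
\begin{equation}\label{theta class}
(\theta_{il}^{R})^{*}\cO(1)\sim N_{i}+R\nu_{il}.
\end{equation}
Letting $R\to\infty$ shows that $\nu_{il}$ is nef.
Put $\nu_{i}=\sum_{l}\nu_{il}$ and define nef classes
\[
P=\sum_{i\leq m}w_{i}H_{i}+t\sum_{i<m}N_{i},\qquad M=\sum_{i<m}(\mu_{i}^{-}+\nu_{i}).
\]

\begin{lem}\label{volumes}
We have $(P^{b}\cdot M^{d-b})\geq w$. Moreover $P+M\leq c\sum_{i}w_{i}H_{i}$ for a constant $c$, and $(\sum_{i}w_{i}H_{i})^{d}\ll w$.
\end{lem}

\begin{proof}
Let $t'=\dim T_{B}$ and $a'=b-t'$. Since $L_{1}\leq H_{1}$,
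\[
(P^{b}\cdot M^{d-b})\geq w_{1}^{b}\,\Bigl(L_{1}^{a'}\prod_{i<m}(\mu_{i}^{-})^{a'}\Bigr)_{A_{C}}\,\Bigl(H_{1}^{t'}\prod_{i<m}\nu_{i}^{t'}\Bigr)_{Y},
\]
where $Y$ is a fiber of $W\longrightarrow A_{C}$.
The first intersection number is a positive multiple of the degree of the isogeny $p\mapsto(p_{1},(s_{i}p_{i}-s_{i+1}p_{i+1})_{i})$ of $(B/T_{B})^{m}$. This degree is $\prod_{i\geq2}w_{i}^{a'}$.

On $Y$, the classes $H_{1},\nu_{1},\dots,\nu_{m-1}$ are pulled back from very ample classes on $m$ varieties of dimension $t'$.
The map to the product of these varieties is generically finite and factors through the isogeny $p\mapsto(p_{1},(w_{i}p_{i}-w_{i+1}p_{i+1})_{i})$ of $T_{B}^{m}$.
So the second number is at least $\prod_{i\geq2}w_{i}^{t'}$. This proves the first assertion.

Fix $e_{0}\in\cE_{0}$.
Write the functions $e/e_{0}$, for $e\in\cE_{\pm\chi_{l}}$, as quotients of forms in $y$ with a common denominator.
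This denominator does not vanish at the $x_{i}$, since they are far out in a generic sequence.
Thus $\theta_{il}^{1}$ is given on $C$ by forms of degrees $O(w_{i})$ in $y(p_{i})$ and $O(w_{i+1})$ in $y(p_{i+1})$.
Together with \eqref{cube} and \eqref{theta class}, this gives the second assertion.
The third holds because $(H^{b}\cdot\overline{C}_{i})=(H^{b}\cdot\overline{B})$.
\end{proof}

Put $W_{0}=W$, and let $W_{i}$ be the normalization of the graph of $\psi\circ\rho_{i}$ over $W_{i-1}$.
We keep the same symbols for pull-backs to these varieties.
On $W_{i}$ let $\Phi_{i}=(\psi\circ\rho_{i})^{*}\cO(1)$.
The inverse image of $Z$ under $\rho_{i}$ is an effective Cartier divisor $E_{i}\sim H_{i}-\Phi_{i}$ on $W_{i}$.
The next proposition is the key step.

\begin{prop}\label{count}
There is an integer $R\geq1$, independent of the $x_{i}$ and $s_{i}$, with the following property.
For each choice of the $x_{i}$ and $s_{i}$ there is $I\subset\{1,\dots,m\}$ with $\#I\geq m/2$ such that, as $k\to\infty$,
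\[
h^{0}\Bigl(W_{m},\,k\bigl(P+RM-\kappa\sum_{i\in I}w_{i}E_{i}\bigr)\Bigr)\geq\Bigl(\frac{w}{2}-o(1)\Bigr)\frac{k^{d}}{d!}.
\]
\end{prop}

\begin{proof}
Write $\Psi(\lambda)=(\lambda P+RM)^{d}=\sum_{j}a_{j}\lambda^{j}R^{d-j}$.
By Lemma \ref{volumes}, $0\leq a_{j}\ll w$ and $a_{b}\geq w$.
So we can fix $R$, independently of the $x_{i}$ and $s_{i}$, such that
\[
\sum_{j>b}d\,a_{j}(\kappa+1)^{j}R^{d-j}\leq a_{b}R^{d-b}\leq\Psi(1).
\]
Put $\cL=P+RM$ and $\cL'=(\kappa+1)P+RM$.
Separating the terms with $j\leq b$ from the others, we obtain
\begin{equation}\label{Psi}
(\cL'^{d})\leq2(\kappa+1)^{b}(\cL^{d}),\qquad(\kappa+1)\Psi'(\kappa+1)\leq(b+1)\Psi(\kappa+1).
\end{equation}
Let $\gamma_{i}=dw_{i}(\cL'^{d-1}\cdot H_{i})/(\cL'^{d})$ and $\gamma=(b+1)/(\kappa+1)$.
Since $\Psi'(\kappa+1)=d(\cL'^{d-1}\cdot P)$, we have $\sum_{i}\gamma_{i}\leq\gamma$.
Hence $I=\{i\mid\gamma_{i}\leq2\gamma/m\}$ has at least $m/2$ elements.

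\begin{claim}\label{codim}
The subscheme $Z_{i}=\rho_{i}^{-1}(Z)$ of $W_{i-1}$ has codimension at least two.
\end{claim}

\noindent{\it Proof.}
The $i$-th factor $B$ of $B^{m}$ acts on $W_{i-1}$, because $\psi\circ\rho_{j}$ is invariant under it for $j<i$.
The map $\rho_{i}$ is equivariant, so over $C_{i}$ it is a trivial fibration.
By $(*)$, $Z_{i}$ has codimension at least two there.
A prime divisor that does not meet $\rho_{i}^{-1}(C_{i})$ is $B$-stable, so its image contains a $B$-orbit of $\overline{C}_{i}$.
By $(*)$ again, it is not contained in $Z_{i}$.
\hfill$\blacksquare$

\medskip
Let $v_{i}$ be the dimension of the space of sections on $W_{i}$ of
\[
\mathcal N_{i}=k\bigl(\cL-\kappa\sum_{j\in I,\,j\leq i}w_{j}E_{j}\bigr).
\]
Then $v_{0}=((\cL^{d})+o(1))k^{d}/d!$, and $v_{i}=v_{i-1}$ for $i\notin I$.

Let $i\in I$ and put $r=k\kappa w_{i}$.
A section of $\mathcal N_{i-1}\otimes\cI_{Z_{i}}^{r}$ gives a section of $\mathcal N_{i}$.
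Since $W_{i-1}$ is normal, Claim \ref{codim} shows that the two equations of $Z_{i}$ form a regular sequence.
Therefore $\cI_{Z_{i}}^{j}/\cI_{Z_{i}}^{j+1}\simeq\cO_{Z_{i}}(-jH_{i})^{\oplus(j+1)}$, and the cycle of $Z_{i}$ has class $H_{i}^{2}$.
Put $\cL''=\cL+\kappa\sum_{j\in I,\,j<i}w_{j}\Phi_{j}$.
The class $k\cL''-(\mathcal N_{i-1}-jH_{i})$ is base point free for $j\geq0$, so
\[
v_{i-1}-v_{i}\leq\sum_{j<r}(j+1)\,h^{0}(Z_{i},\mathcal N_{i-1}-jH_{i})\leq\frac{r(r+1)}{2}\,h^{0}(Z_{i},k\cL'').
\]
The class $\cL''$ is nef and $\cL''\leq\cL'$.
By the Khovanskii--Teissier inequality \cite[\S1.6]{laz},
\[
(\cL''^{d-2}\cdot H_{i}^{2})\leq(\cL'^{d-2}\cdot H_{i}^{2})\leq(\cL'^{d-1}\cdot H_{i})^{2}/(\cL'^{d}).
\]
Asymptotic Riemann--Roch for nef classes on $Z_{i}$ \cite[\S1.4]{laz} now gives
\[
v_{i-1}-v_{i}\leq\Bigl(\frac{\kappa^{2}\gamma_{i}^{2}}{2}(\cL'^{d})+o(1)\Bigr)\frac{k^{d}}{d!}.
\]
Finally, by \eqref{Psi} and \eqref{parameters},
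\[
\sum_{i\in I}\frac{\kappa^{2}\gamma_{i}^{2}}{2}(\cL'^{d})\leq\frac{\kappa^{2}\gamma^{2}}{m}(\cL'^{d})\leq\frac{2(b+1)^{2}(\kappa+1)^{b}}{m}(\cL^{d})=\frac{(\cL^{d})}{2}.
\]
Since $(\cL^{d})\geq w$, the proposition follows.
\end{proof}

\subsection{Coordinates and Taylor expansions}

From now on $R$ is fixed.
Let $\Xi$ be the finite set of non-zero rational functions $y_{j}/y_{0}$ and $e/e_{0}$, where $e$ runs through $\cE_{0}$ and the $\cE_{\pm R\chi_{l}}$.
Let $S$ be a dense affine open subset of $X/B$.
Each $\xi\in\Xi$ satisfies an equation $G_{\xi}(z,\xi)=0$ with coefficients in $\cO(S)$ and $\partial_{\xi}G_{\xi}(z,\xi)\neq0$.
Choose a dense open set $U\subset X$ such that:
\begin{itemize}
\item $y_{0}$ and $e_{0}$ have no zero on $U$, and all $\xi$ and $\partial_{\xi}G_{\xi}(z,\xi)$ are units on $U$;
\item $(q,z)$ is a finite \'etale morphism from $U$ onto an open set $\{\Delta\neq0\}$ of $S\times\A^{b}$, and $\cO(U)$ is free over $\cO(S)[z,1/\Delta]$.
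\end{itemize}
We may assume that all terms of our sequence lie in $U$.

By a {\it monomial} we mean a function $\xi^{\alpha}$ on $U^{m}$ that is a product of functions $\xi(p_{i})$ with $\xi\in\Xi$.
We expand functions on $C$ at $x=(x_{1},\dots,x_{m})$ in the local coordinates $\mathbf z_{i}=z(p_{i})-z(x_{i})$.
The following lemma is a form of Eisenstein's theorem.

\begin{lem}\label{jets}
There is a constant $c_{1}\geq1$ with the following property.
Fix $\tau=(\tau_{1},\dots,\tau_{m})$. For each monomial $\xi^{\alpha}$ of degree at most $D_{i}$ in the $i$-th factor, let $J_{\alpha}$ be the coefficient of $\mathbf z^{\tau}$ in $\xi^{\alpha}/\xi^{\alpha}(x)$. Then
\[
h(1:(J_{\alpha})_{\alpha})\leq c_{1}\sum_{i}\bigl(|\tau_{i}|h^{+}(x_{i})+D_{i}\bigr).
\]
\end{lem}

\begin{proof}
Work on the $i$-th factor and write $\xi/\xi(x_{i})=1+\zeta$.
Expanding $G_{\xi}=0$ gives
\[
\zeta=\sum_{\tau',j}\omega_{\tau',j}(x_{i})\,\mathbf z_{i}^{\tau'}\zeta^{j}.
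\]
This is a finite sum over pairs with $\tau'\neq0$ or $j\geq2$, and the $\omega_{\tau',j}\in\cO(U)$ are fixed functions.
By induction, each coefficient of $\zeta$ of order $n$ is a universal polynomial of degree at most $2n-1$ in the $\omega(x_{i})$, with non-negative integer coefficients.
These integers add up to at most $c^{n}$, by the analytic implicit function theorem applied with all $\omega$ equal to $1$.

Let $\Omega_{i,v}$ be the maximum of $1$ and all $|\omega(x_{i})|_{v}$.
At a finite place we get $|J_{\alpha}|_{v}\leq\prod_{i}\Omega_{i,v}^{2|\tau_{i}|}$.
At an infinite place $1+\zeta$ is majorized by $\prod_{j=1}^{b}(1-c\Omega_{i,v}^{2}\mathbf z_{ij})^{-1}$, so the same bound holds with the extra factor $\prod_{i}(2c)^{|\tau_{i}|}2^{bD_{i}}$.
Since $\sum_{v}\log\Omega_{i,v}\ll h^{+}(x_{i})$, the lemma follows.
\end{proof}

By \eqref{cube}, the class $P+RM-\kappa\sum_{i\in I}w_{i}E_{i}$ is linearly equivalent to $\cA-\cB$, where
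\begin{align*}
\cA&=\sum_{i}w_{i}H_{i}+\sum_{i<m,\,l}(N_{i}+R\nu_{il})+2R\sum_{i<m}N_{i}+\kappa\sum_{i\in I}w_{i}\Phi_{i},\\
\cB&=R\sum_{i<m}\mu_{i}^{+}+\kappa\sum_{i\in I}w_{i}H_{i}.
\end{align*}

Take the Segre product of the appropriate Veronese powers of the maps $y(p_{i})$, $\theta_{il}^{R}$, $(e(p_{i}))_{e\in\cE_{0}}$ and $\psi(p_{i})$.
This is a morphism $\Theta$ on $W_{m}$, birational onto its image, with $\Theta^{*}\cO(1)\sim\cA$.
On $U^{m}$ its coordinates are monomials of degree $O(w_{i})$ in the $i$-th factor.
By Lemma \ref{volumes}, $(\cA^{d})\ll w$.

The class $\cB$ is generated by the sections
\[
\prod_{i<m}e^{(i)}(s_{i}p_{i}+s_{i+1}p_{i+1})^{R}\prod_{i\in I}y_{j_{i}}(p_{i})^{\kappa w_{i}},\qquad e^{(i)}\in\cE_{0},\quad0\leq j_{i}\leq N.
\]
Call them $\beta_{j}$, and let $\beta$ be the morphism they define.
Their number is $O(1)$.

For $p\in C\cap U^{m}$ we have
\begin{equation}\label{crude}
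h(\Theta(p))+h(\beta(p))\ll\sum_{i}w_{i}h^{+}(p_{i}).
\end{equation}
We also need a precise estimate for the difference. By \eqref{neron},
\[
\sum_{l}h(\theta_{il}^{R}(p))=t\bigl(w_{i}\|p_{i}\|^{2}+w_{i+1}\|p_{i+1}\|^{2}\bigr)+R\,|w_{i}p_{i}-w_{i+1}p_{i+1}|+O(w_{1}).
\]
Using the parallelogram law and $\|p_{i}\|^{2}\leq h(p_{i})+O(1)$, we obtain
\begin{equation}\label{difference}
\begin{aligned}
h(\beta(p))-h(\Theta(p))\geq{}&\kappa\sum_{i\in I}w_{i}\bigl(h(p_{i})-h(\psi(p_{i}))\bigr)-(1+2t)\sum_{i}w_{i}h(p_{i})\\
&-R\sum_{i<m}|w_{i}p_{i}-w_{i+1}p_{i+1}|\\
&-R\sum_{i<m}\|s_{i}p_{i}-s_{i+1}p_{i+1}\|^{2}-O(w_{1}).
\end{aligned}
\end{equation}

\subsection{The auxiliary functions}\label{subsec:end}

\begin{proof}[Proof of Theorem \ref{main gcd}]
Let $\eta>0$ be small.
The implied constants below depend on the data fixed so far, but not on $\eta$, the $x_{i}$, the $s_{i}$ or $k$.

By \eqref{cauchy} and the choice of $B$, we can take $x_{1},\dots,x_{m}$ arbitrarily far out in the sequence so that their heights $h_{i}\geq1$ satisfy
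\[
h^{+}(q(x_{i}))\leq\eta h_{i},\qquad h_{i}\leq\eta h_{i+1},\qquad
\Bigl|\frac{x_{i}}{h_{i}}-\frac{x_{i+1}}{h_{i+1}}\Bigr|+\Bigl\|\frac{x_{i}}{\sqrt{h_{i}}}-\frac{x_{i+1}}{\sqrt{h_{i+1}}}\Bigr\|^{2}<\eta.
\]
Put $s_{i}=\lceil\sqrt{\Lambda/h_{i}}\,\rceil$, with $\Lambda$ so large that
\[
\Lambda\leq w_{i}h_{i}\leq2\Lambda,\qquad|w_{i}x_{i}-w_{i+1}x_{i+1}|+\|s_{i}x_{i}-s_{i+1}x_{i+1}\|^{2}\leq\eta\Lambda.
\]
Then
\begin{equation}\label{small}
w_{i}\leq w_{i}h^{+}(q(x_{i}))\leq2\eta\Lambda,\qquad w_{i}/w_{i+1}\geq1/(2\eta).
\end{equation}
By \eqref{assumption}, \eqref{difference} and \eqref{parameters},
\begin{equation}\label{lower}
h(\beta(x))-h(\Theta(x))\geq\Bigl(\frac{\kappa\epsilon}{2}-2-4t\Bigr)m\Lambda-O(\eta\Lambda)\geq m\Lambda-O(\eta\Lambda).
\end{equation}
We shall prove an upper bound that contradicts this.

Let $k$ be large in terms of all previous choices.
Let $\mathcal S_{k}\subset H^{0}(W_{m},k\cA)$ be spanned by the products of $k$ coordinates of $\Theta$.
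Choose a basis of $\mathcal S_{k}$ among these products, and regard its elements as monomials $\xi^{\alpha}$ on $C\cap U^{m}$.
They have degree $O(kw_{i})$ in the $i$-th factor, so $\log\dim\mathcal S_{k}\ll kw_{1}$.

\begin{claim}\label{aux}
There are $F_{j}=\sum_{\alpha}c_{j\alpha}\xi^{\alpha}\in\mathcal S_{k}$, not all zero, such that $F_{j}\beta_{j'}^{k}=F_{j'}\beta_{j}^{k}$ for all $j,j'$, and $h((c_{j\alpha}))\ll k\eta\Lambda$.
\end{claim}

\noindent{\it Proof.}
Since $\Theta$ is birational onto its image, both $\mathcal S_{k}$ and $H^{0}(W_{m},k\cA)$ have dimension $((\cA^{d})+o(1))k^{d}/d!$.
Hence the sections $F$ of $k(\cA-\cB)$ with $F\beta_{j}^{k}\in\mathcal S_{k}$ for all $j$ form a subspace of codimension $o(k^{d})$.
Each of them gives a solution $F_{j}=F\beta_{j}^{k}$.
By Proposition \ref{count}, the space $\Sigma$ of solutions $(c_{j\alpha})$ has dimension at least $wk^{d}/(3\,d!)$.
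The number of unknowns is $O(wk^{d})$, hence $O(\dim\Sigma)$.
Moreover $\Sigma$ is defined over a fixed number field, since $\Gamma$ is finitely generated.

Consider the points $p\in C\cap U^{m}$ for which all coordinates of all $z(p_{i})$ are roots of unity.
They are dense in $C$, so $\Sigma$ is cut out by evaluating the identities at them.
As $(q,z)$ is finite on $U$, they satisfy $h^{+}(p_{i})\ll h^{+}(q(x_{i}))$.
Each resulting linear form has height at most $kh(\Theta(p))+kh(\beta(p))$, which is $O(k\eta\Lambda)$ by \eqref{crude} and \eqref{small}.
Now apply Lemma \ref{siegel}.
\hfill$\blacksquare$

\medskip
Number the $\beta_{j}$ so that $\beta_{0}(x)\neq0$.
Then $F_{j}=F_{0}\,(\beta_{j}/\beta_{0})^{k}$, and $F_{0}\neq0$ on $C$.
Put $\sigma=1/(4c_{1})$.

\begin{claim}\label{index}
If $\eta$ is small enough and the $x_{i}$ are far enough out in the sequence, then the index of $F_{0}$ at $x$ with respect to $(kw_{1},\dots,kw_{m})$ is less than $\sigma$.
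\end{claim}

\noindent{\it Proof.}
The map $z$ makes $C\cap U^{m}$ a finite \'etale cover, of fixed degree, of an open subset of $(\A^{b})^{m}$.
Replace $\Delta$ by a power. Then multiplication by $\Delta\xi$ on $\cO(U)$, for $\xi\in\Xi\cup\{1\}$, is given by a matrix over $\cO(S)[z]$.
Specialized at $q(x_{i})$, the entries of these matrices have bounded degree, and their coefficients have joint affine height $O(h^{+}(q(x_{i})))$.

Multiply $F_{0}$ by $\prod_{i}\Delta(p_{i})^{n_{i}}$, where $n_{i}=O(kw_{i})$ bounds the degrees of the monomials in the $i$-th factor.
Let $Q$ be the norm of this product.
It is the determinant of a matrix of fixed size.
That matrix is a linear combination, with coefficients $c_{0\alpha}$, of tensor products whose $i$-th factor is a product of $n_{i}$ of the specialized matrices.
Thus $Q$ is a polynomial of degree at most $D_{i}=c_{2}kw_{i}$ in the $i$-th block, for a fixed integer $c_{2}$.
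Estimating place by place, with $\ell^{1}$-norms at the infinite places, gives
\[
h(Q)\ll h((c_{j\alpha}))+\log\dim\mathcal S_{k}+\sum_{i}kw_{i}h^{+}(q(x_{i}))\ll k\eta\Lambda.
\]
We have $Q\neq0$ because $C$ is irreducible.
Also $F_{0}$ divides $Q$ in the local ring of $C$ at $x$.

Suppose the claim fails.
Then $Q$ has index at least $\sigma/c_{2}$ at $(z(x_{i}))_{i}$ with respect to $(D_{i})$.
By \eqref{small}, Theorem \ref{product} applies when $\eta$ is small.
For some $i$ it gives a polynomial $G\neq0$ with $G(z(x_{i}))=0$, of degree bounded independently of $\eta$, and with
\[
h(G)\ll\frac{kw_{1}+k\eta\Lambda}{kw_{i}}\ll\eta h_{i}.
\]
For small $\eta$ this contradicts Lemma \ref{no small}.
\hfill$\blacksquare$

\medskip
Let $\tau$ be an exponent realizing the index of $F_{0}$, and let $F_{j,\tau}$ be the coefficient of $\mathbf z^{\tau}$ in $F_{j}$.
By the minimality of $\tau$,
\[
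F_{j,\tau}=F_{0,\tau}\,(\beta_{j}/\beta_{0})(x)^{k},\qquad F_{0,\tau}\neq0.
\]
So the projective point $(F_{j,\tau})_{j}$ has height $kh(\beta(x))$.
On the other hand $F_{j,\tau}=\sum_{\alpha}c_{j\alpha}\xi^{\alpha}(x)J_{\alpha}$.
Lemma \ref{jets} therefore gives
\[
kh(\beta(x))\leq h((c_{j\alpha}))+kh(\Theta(x))+c_{1}\sum_{i}|\tau_{i}|h^{+}(x_{i})+O(kw_{1}).
\]
By Claim \ref{index}, $\sum_{i}|\tau_{i}|h^{+}(x_{i})\leq\sigma k\max_{i}w_{i}h^{+}(x_{i})\leq4\sigma k\Lambda$.
Dividing by $k$, we obtain
\[
h(\beta(x))-h(\Theta(x))\leq\Lambda+O(\eta\Lambda).
\]
Since $m\geq2$, this contradicts \eqref{lower} when $\eta$ is small.
\end{proof}

\begin{proof}[Proof of Corollary \ref{vojta}]
After enlarging $K$, there is a birational map $\rho$ from $Y$ to an abelian variety $A$ over $K$.
It is a morphism, because $Y$ is smooth.
The class $K_{Y}$ is represented by an effective exceptional divisor.
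As a subscheme, this divisor lies in $\rho^{-1}(Z)$ for some closed subscheme $Z\subset A$ of codimension at least two.
The group $A(K)$ is finitely generated, so Theorem \ref{main gcd} bounds $h_{K_{Y}}$ as required.

Choose an effective divisor $D'$ on $A$ with $\rho^{*}D'-D$ effective.
By \cite[Theorem 2]{fal}, for every $\epsilon'>0$ we have $m_{S}(D',\cdot)\leq\epsilon'h^{+}+O(1)$ on the $K$-points of $A\setminus D'$.
This bounds $m_{S}(D,\cdot)$.
\end{proof}

\section{Arithmetic and dynamical degrees along rational maps}\label{sec:dyn}

In this section we write $q=q_{\varphi}$.

\subsection{Dynamical degrees}

Suppose $f$ is surjective, and let $q_{\infty}\colon X\longrightarrow X/B_{\infty}$ be the quotient map.
The group $B_{\infty}$ is the identity component of $\bigcap_{j\geq0}g^{-j}(B_{\varphi})$.
Hence there is $j_{0}$ such that
\begin{equation}\label{window}
(q,\,q\circ f,\,\dots,\,q\circ f^{j_{0}})\ \text{induces a finite morphism on $X/B_{\infty}$.}
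\end{equation}

\begin{proof}[Proof of Theorem \ref{main}(1)]
For $c\in X(\QQ)$ choose $c'$ with $g^{n}(c')=c$.
Then $T_{c}\circ f^{n}=f^{n}\circ T_{c'}$, so $\deg(\varphi\circ T_{c}\circ f^{n})=\deg(\varphi\circ f^{n})$ by Remark \ref{degrees}(1).
The translates of $\varphi$ generate the function field of the quotient of $X$ by the stabilizer of $\varphi$, and finitely many of them suffice.
By Remark \ref{degrees}(3),
\[
\deg(\varphi\circ f^{n})\asymp\deg(q\circ f^{n}).
\]
By \eqref{window} and Remark \ref{degrees}(2)(3),
\[
\deg(q\circ f^{n})\ll\deg(q_{\infty}\circ f^{n})\ll\sum_{j\leq j_{0}}\deg(q\circ f^{n}\circ f^{j})\ll\deg(q\circ f^{n}).
\]
Finally $q_{\infty}\circ f^{n}=\bar f^{n}\circ q_{\infty}$.
Thus $\deg(\varphi\circ f^{n})\asymp\deg\bar f^{n}$.
\end{proof}

\subsection{Arithmetic degrees}

Let $F\in\Z[\lambda]$ be the monic minimal polynomial of $g$ (see \cite[\S3]{ms}), and put $x_{n}=f^{n}(x)$.

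\begin{lem}\label{orbit}
The sequence $x_{n}$ lies in a finitely generated subgroup $\Gamma$ and satisfies the linear recurrence with characteristic polynomial $(\lambda-1)F(\lambda)$.
If it is Zariski dense, then $f$ is surjective and the sequence is generic.
\end{lem}

\begin{proof}
We have $x_{n+1}-x_{n}=g^{n}(x_{1}-x_{0})$.
This gives the recurrence, and hence $\Gamma$.

Suppose the orbit is dense.
Then $f$ is dominant, so $g$ is an isogeny and $f$ is finite \'etale.
Suppose a proper closed subset $Y$ contains infinitely many terms.
By Theorem \ref{known}(2), it contains all terms along an arithmetic progression.
Then finitely many of the $f^{j}(Y)$ cover all but finitely many terms, which contradicts density.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)(3)]
(2) By Lemma \ref{orbit}, $\varphi$ is defined at $x_{n}$ for large $n$, and every $x_{j}$ has a dense orbit under every iterate of $f$.
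By (1), $\delta_{f^{r}}(\varphi)=\delta_{f}(\varphi)^{r}$.
So we may replace $f$ by an iterate and treat the residue classes separately.
Hence we may assume that no quotient of two distinct roots of $(\lambda-1)F(\lambda)$ is a root of unity.

Let $a_{i}(n)$ be the coordinates of $q(x_{n})$ in a basis of $q(\Gamma)$ modulo torsion.
Define $b_{j}(n)$ in the same way from the images in the maximal abelian quotient of $X/B_{\varphi}$.
By Corollary \ref{comparable} and \S\ref{subsec:canonical},
\[
h^{+}(\varphi(x_{n}))\asymp h^{+}(q(x_{n}))\asymp1+\sum_{i}|a_{i}(n)|+\sum_{j}|b_{j}(n)|^{2}.
\]
By Theorem \ref{known}(3), the $n$-th root of the right-hand side converges. So $\alpha_{f}(x;\varphi)$ exists.
By \eqref{window},
\[
h^{+}(q_{\infty}(x_{n}))\asymp\sum_{j\leq j_{0}}h^{+}(q(x_{n+j})),
\]
and therefore $\alpha_{f}(x;\varphi)=\alpha_{\bar f}(q_{\infty}(x))$.
The $\bar f$-orbit of $q_{\infty}(x)$ is dense.
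By \cite[Theorem 1.1(2)]{ms} and (1), this number is $\delta_{\bar f}=\delta_{f}(\varphi)$.

(3) The closures of the tails of the orbit stabilize to a closed set $Y$, and $f$ permutes the irreducible components of $Y$ cyclically.
Let $r$ be their number.
A tail of each residue class modulo $r$ is a dense $f^{r}$-orbit in one component $Y'$.
By Lemma \ref{orbit} and Theorem \ref{known}(1), $Y'$ is a coset, so it is isomorphic to a semi-abelian variety.

If $Y'$ lies in the indeterminacy locus of $\varphi$, we are in the first case.
Otherwise apply Lemma \ref{orbit} and (2) to $f^{r}|_{Y'}$ and $\varphi|_{Y'}$.
The limit along the class exists, and its $r$-th power is the dynamical degree of $g^{r}$ on a subquotient of $X$.
Write $\rho(G)$ for the largest absolute value of a root of a polynomial $G$.
By \cite[Theorem 1.6]{ms}, this dynamical degree is $1$, or $\rho(G)$ for an irreducible factor $G$ of the minimal polynomial of $g^{r}$ on $T$, or $\rho(G)^{2}$ for such a factor on $A$.
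By \cite[Theorem 1.1(1)(3)]{ms}, all these numbers belong to $A(f^{r})=\{\alpha^{r}\mid\alpha\in A(f)\}$.
\end{proof}

\subsection{The asymptotic formula}

\begin{lem}\label{good compactification}
Let $\varphi$ be a rational map from a semi-abelian variety $X$ to $\P^{N}$.
There is an equivariant compactification on which the indeterminacy locus of $\varphi$ contains no stratum.
\end{lem}

\begin{proof}
Represent $\varphi$ by sections of a power of $\pi^{*}L$ on $X$, and let $\Pi$ be the convex hull of the weights occurring in them.
Choose a smooth projective fan refining the normal fan of $\Pi$.
Each maximal cone determines a closed stratum, isomorphic to $A$, and a vertex $\chi$ of $\Pi$.

Locally over $A$, divide the sections by $\chi$.
They become regular on the chart of that cone, and they restrict on the closed stratum to their components of weight $\chi$.
These components are not all zero.
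So $\varphi$ is defined at the generic point of every closed stratum.
This suffices, since the closure of any stratum contains a closed stratum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
(1) follows from Lemma \ref{orbit} and Theorem \ref{main gcd}.

(2) Let $Z$ be the base scheme of the linear system in $|D_{\varphi}|$ that defines $\varphi$ on the chosen compactification of $X/B_{\varphi}$.
It is supported on the indeterminacy locus, so it has codimension at least two and contains no stratum.
For large $n$,
\[
h(\varphi(x_{n}))=h_{D_{\varphi}}(q(x_{n}))-h_{Z}(q(x_{n}))+O(1).
\]
The sequence $q(x_{n})$ lies in $q(\Gamma)$ and is generic in the positive-dimensional group $X/B_{\varphi}$.
So its height tends to infinity, and $h_{Z}(q(x_{n}))=o(h^{+}(q(x_{n})))$ by Theorem \ref{main gcd}.
By Corollary \ref{comparable}, the last two terms above are $o(h(\varphi(x_{n})))$.
\end{proof}

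\end{document}
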